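\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hi}{\mathscr H}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hess}{Hess}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\begin{document}

\title[Collapse with a lower curvature bound]{Collapse with a Lower Curvature Bound: a Topological Criterion for Spectral Continuity of Dirac Operators}
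\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let closed spin manifolds with sectional curvature bounded below converge to a compact space $X$. We determine exactly when their Dirac spectral triples subconverge for the spectral propinquity. We assume no upper curvature bound, no symmetry, and no smoothness of $X$. The answer depends only on the spin diffeomorphism type of the fiber over a regular point. If this fiber is an infranilmanifold with $r>0$ independent affine-parallel spinors, the triples subconverge to a spectral triple of multiplicity exactly $r$ over $X$, which recovers the metric of $X$ and obeys Weyl's law. In every other case the whole Dirac spectrum escapes to infinity. As applications, we count the small Dirac eigenvalues of almost nonnegatively curved manifolds, and we treat collapse along the orbits of a compact connected group, fixed points allowed.
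\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The spectrum of the Laplacian on functions survives collapse. Fukaya proved this under two-sided curvature bounds \cite{Fu}, and Cheeger and Colding under a lower Ricci bound \cite{CC}. The Dirac operator is more delicate. When a circle shrinks, one spin structure keeps an eigenvalue at $0$, while for the other every eigenvalue diverges.

Under \emph{two-sided} bounds on sectional curvature, this phenomenon is explained by the work of Ammann and B\"ar \cite{AB}, Lott \cite{Lo} and Roos \cite{Ro}. The fibers are then infranilmanifolds, the metric is almost invariant along them \cite{CFG}, and the spinors which survive are those that are affine-parallel along the fibers. With only a lower bound, none of this structure is given. Any nonnegatively curved manifold can be a fiber \cite{Ya}, curvature can concentrate, and the limit is an Alexandrov space.

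Noncommutative geometry gives the problem a sharper form. Latr\'emoli\`ere's spectral propinquity \cite{La22} compares whole spectral triples, and convergence for it implies convergence of spectra \cite{La24}. Farsi and Latr\'emoli\`ere \cite{FL} proved convergence for families $D_h+\varepsilon^{-1}D_v$ with compatible horizontal and vertical parts, and applied this to principal circle bundles with projectable spin structure. Their work raises a basic question: \emph{which Riemannian collapses are collapses of spectral triples?}

We answer this question under a lower bound on sectional curvature. A convergent sequence $M_i\to X$ has a \emph{regular fiber} $F_i$, a closed manifold with trivialized normal bundle. If $F_i$ is an infranilmanifold, let $r(F_i)$ be the dimension of the space of spinors of $M_i$ along $F_i$ which are parallel for the canonical flat connection. Otherwise let $r(F_i)=0$. This is an invariant of the spin diffeomorphism type of $F_i$, the dimension $n$ being fixed. It is at most $2^{\lfloor n/2\rfloor}$, so every sequence splits into finitely many subsequences on which it is constant.

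\begin{theorem*}[Theorem \ref{main}]
Let closed connected spin $n$-manifolds $M_i$ with $\sec\geq-1$ converge to a compact space $X$ of dimension $k$, and let $r(F_i)=r$ for large $i$.
\begin{enumerate}
\item If $r=0$, the Dirac spectrum of $M_i$ escapes to infinity, and no subsequence converges for the spectral propinquity.
\item If $r>0$, the Dirac spectral triples subconverge for the spectral propinquity to a triple $(C(X),L^2(X,\mu;\C^r),D)$ which induces the metric of $X$, and
\[
\#\{\text{eigenvalues of $D$ in }[-\lambda,\lambda]\}\sim r\,\frac{\omega_k\mathcal H^k(X)}{(2\pi)^k}\,\lambda^k .
\]
\end{enumerate}
\end{theorem*}

Thus the criterion known for bounded curvature holds without the upper bound, although the geometry behind it is no longer available. A single bounded eigenvalue forces the fiber to be infranil. Conversely, the topology of one fiber produces the whole limiting triple, whatever the singular fibers are. Sectional curvature cannot be replaced by Ricci curvature, since a shrinking Ricci-flat K3 surface keeps its harmonic spinors. Subsequences are needed because, even with bounded curvature, $D$ is not determined by $X$ and the fiber \cite{Lo,Ro}.

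We now describe the structure of the paper and the sources of the methods. Section \ref{s:intro} contains introductory material. Section \ref{s:cover} shows that a fiber is infranil when it has an almost Euclidean local cover. It uses the embedding by distance functions of Gromov and Fukaya, and a smoothing in the spirit of \cite{FIKLN}. Section \ref{s:nil} computes the blow-up of the Dirac operator for infranil fibers. Its first step, Lemma \ref{up}, is a case of a theorem of Naber and Zhang \cite{NZ}, of which we give a short proof.

Section \ref{s:other} treats all other fibers. We count geodesics of index $0$ and $1$ by an integral formula going back to Berger and Bott \cite{BB}, and build local covers from Gromov's short homotopies \cite{Gr}. This shows that the \emph{average} scalar curvature diverges. Related work has been announced by Cabezas-Rivas and Wilking \cite{CW}, namely an almost flat manifold theorem under mixed curvature bounds. Averages do not control Dirac eigenvalues in general \cite{AB2}. To make them do so, we pass to a spacelike graph in a Lorentzian cone, which exists by a theorem of Gerhardt \cite{Ge}, and we carry the eigenspinor over to it. Section \ref{s:main} proves the main theorem, and Section \ref{s:ex} gives examples.

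\section{Introductory Material}\label{s:intro}

\begin{convention}
Manifolds are connected and $n\geq2$. We write $m=n-k$, $\omega_k$ for the volume of the unit ball of $\R^k$, and $\mathbb S$ for the complex spinor module of $\R^n$. In compactness arguments we pass to subsequences without comment.
\end{convention}

\subsection{The spectral propinquity}

A spectral triple $(C(X),\Hi,D)$ \emph{induces the metric} of a compact metric space $X$ if $\|[D,f]\|=\Lip(f)$ for all real $f\in C(X)$, infinite values included. Such a triple is metric. We write $\mathsf{DN}(\xi)=\|\xi\|+\|D\xi\|$ for the graph norm, and $\mathcal B(D)$ for its closed unit ball, which is compact in $\Hi$. We use tunnels and the spectral propinquity as defined in \cite[\S2]{FL}. If triples converge for this metric, every eigenvalue of the limit is a limit of eigenvalues \cite{La24}.

The next lemma uses the usual direct sum tunnels; compare \cite{FL,La26}.

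\begin{lemma}\label{tunnel}
Let $X_i\to X$ be disjoint closed subsets of a compact metric space $\mathcal Z$. Let $(C(X_i),\Hi_i,D_i)$ and $(C(X),\Hi,D)$ induce their metrics. Suppose that isometries $J_i:\Hi\to\Hi_i$ satisfy:
\begin{enumerate}
\item the Hausdorff distance from $J_i\mathcal B(D)$ to $\mathcal B(D_i)$ tends to $0$;
\item $\|fJ_i\eta-J_if\eta\|\to0$ for $f\in C(\mathcal Z)$ and $\eta\in\Hi$;
\item $\|e^{\mathrm itD_i}J_i\eta-J_ie^{\mathrm itD}\eta\|\to0$ for $\eta\in\Hi$, locally uniformly in $t$.
\end{enumerate}
Then the triples converge for the spectral propinquity.
\end{lemma}

\begin{proof}
By McShane's theorem, the Lipschitz seminorm of $X_i\sqcup X$ defines a tunnel. Its extent is at most the Hausdorff distance from $X_i$ to $X$. By compactness there are $\delta_i\to0$, larger than the distance in (1), such that $\|fJ_i\eta-J_if\eta\|\leq\delta_i\Lip(f)\mathsf{DN}(\eta)$. Set
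\[
\mathsf{TN}(\xi,\eta)=\max\{\mathsf{DN}(\xi),\mathsf{DN}(\eta),\delta_i^{-1}\|\xi-J_i\eta\|\}.
\]
Its quotients are the two graph norms, by (1). The choice of $\delta_i$ gives the modular Leibniz inequality. The inner Leibniz inequality holds for the seminorm $|z-w|/\delta_i$ on $\C\oplus\C$. So we have metrical tunnels whose extents tend to $0$. For $(\xi,\eta)$ and $(\xi',\eta')$ in the unit ball of $\mathsf{TN}$,
\[
|\langle\xi',e^{\mathrm itD_i}\xi\rangle-\langle\eta',e^{\mathrm itD}\eta\rangle|\leq2\delta_i+\|e^{\mathrm itD_i}J_i\eta-J_ie^{\mathrm itD}\eta\|.
\]
By (3) and the compactness of $\mathcal B(D)$, the separation of the two unitary groups on any bounded time interval tends to $0$.
\end{proof}

\subsection{Standard estimates}

Let $M$ be closed and spin, with $\Ric\geq-(n-1)$. The Lichnerowicz formula $D^2=\nabla^*\nabla+\Sc/4$, semigroup domination \cite{HSU} and the Li--Yau estimate \cite{LY} give, for $t\leq1$,
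\begin{equation}\label{heat}
\|\nabla\psi\|^2\leq\|D\psi\|^2+C\|\psi\|^2,\qquad |e^{-tD^2}(x,y)|\leq\frac{Ce^{-d(x,y)^2/5t}}{\vol B(x,\sqrt t)} .
\end{equation}
If the diameter is bounded and the measure is normalized to mass $1$, it follows that
\begin{equation}\label{sup}
\Tr e^{-tD^2}\leq C(t),\qquad \sup|\psi|^2\leq Ce^{\lambda^2}\|\psi\|^2\quad\text{when }D\psi=\lambda\psi .
\end{equation}

Let $M_i\to X$ with $\sec\geq-1$. We place the $M_i$ and $X$ disjointly in a compact metric space $\mathcal Z$, at Hausdorff distance $\varepsilon_i\to0$. A point of $X$ is \emph{regular} if its tangent cone is $\R^k$. Regular points have full $\mathcal H^k$-measure and form a dense convex set \cite{BGP,Pe}. The normalized volumes $\mu_i$ subconverge to a doubling measure $\mu$ of full support, and $\mu$-almost every point is regular \cite{CC}. We use the usual strong $L^p$ convergence of functions on varying spaces, for which Rellich's theorem holds \cite{KS}.

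\subsection{The regular fiber}\label{ss:fiber}

We recall the fiber of Yamaguchi's theory \cite{Ya} in a convenient form.

\begin{definition}
A \emph{$(\delta,s)$-chart} at $x\in M$ is a $C^1$ map $f:B(x,s)\to\R^k$ with $f(x)=0$ such that:
\begin{enumerate}
\item $|\langle\nabla f^a,\nabla f^b\rangle-\delta_{ab}|\leq\delta$;
\item $|f(\exp_yv)-f(y)-df(v)|\leq\delta s$ along geodesics of length at most $s$ in $B(x,s)$;
\item $\big||f(y)-f(z)|-d(y,z)\big|\leq\delta s$.
\end{enumerate}
\end{definition}

Let $\delta$ be small in terms of $n$. Then $f$ is a proper submersion over $B(0,s/2)$, so $U=f^{-1}(B(0,s/2))$ is the product of a ball and $F=f^{-1}(0)$. Any two points of $F$ are joined in $U$ by a geodesic of length at most $\delta s$. Hence $F$ is connected, and $\pi_1(U,x)=\pi_1(F,x)$ is generated by loops of length at most $3\delta s$.

Two charts at $(x,s)$ are uniformly close up to an element of $O(k)$, by (3). They are then $C^1$-close on $B(x,s/4)$, by (2). Linear interpolation shows that their fibers are isotopic, together with their normal framings. So the fiber is constant over any connected set of pairs $(x,s)$ at which charts exist.

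Let $p\in X$ be regular and $M_i\ni p_i\to p$. For every $\delta>0$ there is $s_0>0$ such that, for large $i$, $M_i$ has a $(\delta,s)$-chart at $x$ whenever
\begin{equation}\label{range}
x\in B(p_i,s_0),\qquad\varepsilon_i/s_0\leq s\leq s_0 .
\end{equation}
Indeed, lift a $k$-strainer $(a_l,b_l)$ at $p$, and average the distance from $a_l$ over a tiny ball about $a_l$ to make it $C^1$. Properties (1) and (3) are the standard strainer estimates \cite[\S\S5,9]{BGP}. Property (2) holds because the distances from $a_l$ and $b_l$ are both semiconcave, and their sum has small gradient.

The fiber of these charts is the \emph{regular fiber} $F_i$. Since the regular set is convex, another choice of $p$ gives the same $F_i$ for large $i$. The bundle $\R^k\oplus TF_i$ inherits a spin structure from $M_i$.

\begin{definition}
A \emph{blow-up} is a sequence $(N_j,x_j)$ of closed spin $n$-manifolds with $\sec\geq-o(1)$, with $(\delta_j,R_j)$-charts $f_j$ at $x_j$ such that $R_j\to\infty$ and $\delta_jR_j\to0$.
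\end{definition}

A blow-up converges to $(\R^k,0)$. We normalize its measures so that the unit ball has mass $\omega_k$; they then converge to Lebesgue measure \cite{CC}. By \eqref{range}, if $s_j\to0$, $\varepsilon_{i_j}/s_j\to0$ and $M_{i_j}\ni x_j\to p$, then $(s_j^{-1}M_{i_j},x_j)$ is a blow-up with fiber $F_{i_j}$.

\subsection{Infranilmanifolds}

An infranilmanifold is a closed manifold $F=\Gamma\backslash\mathcal N$, where $\mathcal N$ is a simply connected nilpotent Lie group, $\Gamma\subset\mathcal N\rtimes\operatorname{Aut}\mathcal N$ acts freely and properly, and $\Gamma\cap\mathcal N$ has finite index in $\Gamma$. A point is allowed. The finite quotient acts faithfully on a lattice in $\mathcal N/[\mathcal N,\mathcal N]$, so its order is bounded in terms of $m=\dim F$. Let $\nabla^{\rm aff}$ be the flat connection for which left-invariant fields are parallel. A spin structure on $\R^k\oplus TF$ lifts its holonomy to $\rho:\Gamma\to\Spin(m)\subset\Spin(n)$.

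\begin{definition}
We set $r(F)=\dim\mathbb S^{\rho(\Gamma)}$. If $F$ is not diffeomorphic to an infranilmanifold, we set $r(F)=0$.
\end{definition}

This does not depend on the infranil structure. Two such structures differ by a diffeomorphism homotopic to the identity \cite{LR}. Its mapping torus is homotopy equivalent to $F\times S^1$, so it is spin by Wu's theorem, and its first mod $2$ cohomology surjects onto that of $F$. Every spin structure of $F$ therefore extends to the mapping torus, and so is preserved.

We need the almost flat manifold theorem together with the connection produced in Ruh's proof.

\begin{theorem}[{\cite{Gr,Ru}; see also \cite[\S3]{CFG}}]\label{ruh}
Let $(F_j,h_j)$ be closed $m$-manifolds of diameter $1$ whose curvature tensors tend to $0$ with all covariant derivatives. For large $j$, $F_j$ has an infranil structure, and $\sup|\nabla^{\rm aff}-\nabla^{h_j}|\to0$.
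\end{theorem}

\section{Blow-ups with Euclidean Covers}\label{s:cover}

Fix a blow-up, with fibers $F_j$. A \emph{Euclidean cover} of it is a sequence of local isometries $\pi_j:(Y_j,o_j)\to(N_j,x_j)$ such that $(Y_j,o_j)\to(\R^n,0)$, and closed balls about $o_j$ of radii tending to infinity are compact. The $\pi_j$ need not be covering maps. Put $\widetilde F_j=\pi_j^{-1}(F_j)$.

\begin{lemma}\label{coord}
A Euclidean cover has smooth coordinates $y_j$ with values in $\R^k\times\R^m$, centered at $o_j$ and defined on larger and larger balls, such that on bounded sets:
\begin{enumerate}
\item the metric converges uniformly to the Euclidean metric, and the connection form of the Gram--Schmidt frame tends to $0$ in $L^1$;
\item $y_j(\exp_yv)=y_j(y)+dy_j(v)+o(1)$;
\item $f_j\circ\pi_j$ converges in $C^1$ to the projection onto $\R^k$, so that $\widetilde F_j$ is a graph over $\R^m$ tending to $0$ in $C^1$;
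\item isometries moving $o_j$ a bounded distance subconverge in $C^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the distance functions of $n$-strainers whose lengths tend to infinity and whose errors tend to $0$, and smooth them at a very small scale \cite{GW}. As in \S\ref{ss:fiber}, they satisfy (2), their gradients are asymptotically orthonormal, and $\Hess y_j^a\leq o(1)$. They form coordinates \cite{BGP}. For a cutoff function $\chi\geq0$ of these coordinates,
\[
\int\chi|\Hess y_j^a|\leq o(1)-C\int\chi\Delta y^a_j=o(1)+C\int\langle\nabla\chi,\nabla y_j^a\rangle\longrightarrow C\int_{\R^n}\partial_a\chi=0 .
\]
This gives (1). If uniformly Lipschitz functions satisfy (2) and converge, their limit is affine, and (2) shows that the convergence is $C^1$. This gives (4), and also (3) after a rotation.
\end{proof}

\begin{proposition}\label{smooth}
If the blow-up has a Euclidean cover, then $F_j$ has a compatible smooth structure and a metric $h_j$ with the following properties. Its diameter tends to $0$. On a fixed neighborhood of $o_j$ in $\widetilde F_j$, it converges smoothly to the Euclidean metric, in coordinates which differ from those of Lemma \ref{coord} by $o(1)$ in $C^1$. In particular, $F_j$ is an infranilmanifold for large $j$.
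\end{proposition}

\begin{proof}
Fix a nonzero smooth nonincreasing function $\varphi\geq0$ which vanishes on $[1,\infty)$. For $y\in\widetilde F_j\cap B(o_j,10)$, put $\Phi_j(y)=\varphi(d(y,\cdot)^2)\in L^2(Y_j;\R)$. Since cut loci are null, $\Phi_j$ is $C^1$. Use the coordinates to identify $L^2(B(o_j,20))$ isometrically with a subspace of $L^2(\R^n)$. By Lemma \ref{coord}, $\Phi_j$ converges in $C^1$ to the smooth embedding $\Phi_\infty(y)=\varphi(|y-\cdot|^2)$ of $\R^m$.

We smooth the image of $\Phi=\Phi_j$, for $j\leq\infty$. Let $\Pi_y$ be the orthogonal projection onto the range of $d\Phi_y$. Fix a smooth $\chi\geq0$, equal to $1$ on $[0,4]$ and to $0$ on $[9,\infty)$, and a small $\tau>0$. For $\xi$ within $\tau$ of some $\Phi(y_0)$ with $|y_0|\leq5$, let $\nu_\xi$ be the probability measure proportional to $\chi(\tau^{-2}\|\xi-\Phi(y)\|^2)\,d\!\vol(y)$. Let $Q(\xi)$ be the spectral projection of $\int\Pi_y\,d\nu_\xi$ for $[\frac12,1]$, and put
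\[
b(\xi)=\int\Phi\,d\nu_\xi,\qquad G(\xi)=(1-Q(\xi))(\xi-b(\xi)).
\]

First let $j=\infty$. On the support of $\nu_\xi$ we have $\Pi_y-Q=O(\tau)$ and $(1-Q)(\Phi(y)-\Phi(y_0))=O(\tau^2)$. The derivative of $\nu_\xi$ has mass $0$ and total variation $O(1/\tau)$. Hence $dQ=O(1)$ and $(1-Q)db=O(\tau)$, so that
\[
dG=1-Q+O(\tau),\qquad G(\Phi(y_0))=O(\tau^2).
\]
For small $\tau$, the set $\Sigma=G^{-1}(0)$ is locally the zero set of the submersion $(1-\Pi_{y_0})G$ onto $\ker\Pi_{y_0}$. It is thus a smooth $m$-manifold. The map $\xi\mapsto G(\xi)+Q(\xi)(\xi-\Phi(y))$ has derivative $1+O(\tau)$, so it has a unique zero $\sigma(y)$ within $\tau/2$ of $\Phi(y)$. Then $\sigma(y)\in\Sigma$ and $d\sigma=d\Phi+O(\tau)$, so $\sigma$ is a local diffeomorphism to $\Sigma$. The construction commutes with Euclidean motions. Therefore $\sigma$ induces a constant multiple of the Euclidean metric; we divide all induced metrics by this constant. Fix $\tau$.

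For finite large $j$, the maps $b_j$ and $Q_j$ are smooth in $\xi$, and they converge with all derivatives to $b_\infty$ and $Q_\infty$. By the implicit function theorem, $\Sigma_j\to\Sigma_\infty$ smoothly and $\sigma_j\to\sigma_\infty$ in $C^1$. Pull back the smooth structure and metric of $\Sigma_j$ by $\sigma_j$.

It remains to descend to $F_j$. Let $y,y'\in B(o_j,2)$ have the same image under $\pi_j$. Lifting at $y'$ the images of the coordinate segments issuing from $y$ defines a local isometry over $N_j$. Exchanging $y$ and $y'$ gives its inverse, so it restricts to an isometry $B(y,5)\to B(y',5)$. The induced unitary intertwines all the constructions near $y$ and $y'$. So the structure descends. Every point of $F_j$ has a lift at distance $o(1)$ from $o_j$, hence $\diam(F_j,h_j)\to0$. Theorem \ref{ruh} applies after rescaling.
\end{proof}

\section{Collapsing Infranil Fibers}\label{s:nil}

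In this section the fibers of the blow-up are infranilmanifolds with $r(F_j)=r$. We assume nothing further about the metrics. Let $Y_j$ be the universal cover of $f_j^{-1}(B(0,R_j/2))$, with deck group $\Gamma_j=\pi_1(F_j)$. The \emph{displacement} of $\gamma\in\Gamma_j$ is $d(\gamma o_j,o_j)$. We use equivariant convergence as in \cite{FY}.

\begin{lemma}\label{up}
The $Y_j$ form a Euclidean cover. The groups $\Gamma_j$ converge to a group $G$ which acts trivially on $\R^k$ and contains the translations of $\R^m$ with finite index.
\end{lemma}

\begin{proof}
Let $(Y_j,\Gamma_j)\to(Y,G)$, so that $Y/G=\R^k$. By the splitting theorem, $Y$ is the product of $\R^k$ and a homogeneous space, and hence $Y=\R^l\times K$ with $K$ compact. It suffices to show that $l\geq n$. For this we may shrink the metrics by factors tending slowly to $0$, and so assume $Y=\R^l$. The orbits of $G$ then have dimension $l-k$.

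The nilpotent lattice in $\Gamma_j$ has bounded index, so it too is generated by elements of displacement $o(1)$. Iterated commutators of these generate the quotients of its lower central series, whose ranks add up to $m$. Starting from the deepest term, choose such commutators $b_1,\dots,b_m$ so that no nonzero power of $b_a$ lies in $\Gamma^{a-1}=\langle b_1,\dots,b_{a-1}\rangle$. Each $b_a$ has displacement $o(1)$.

By properness, $d(b_a^so_j,\Gamma^{a-1}o_j)$ is unbounded in $s$, and it moves in steps of size $o(1)$. Let $G^a$ be the limit of $\Gamma^a$. It follows that for each $t>0$, the orbit $G^a0$ has a point at distance $t$ from both $0$ and $G^{a-1}0$. These orbits are closed submanifolds, so their dimensions increase strictly with $a$. Thus $m\leq l-k$, as required.

We return to the original scale. Now $G$ acts transitively on $\R^m$ and has a closed nilpotent subgroup of finite index. So its identity component $G_0$ is nilpotent and transitive. Write an element of its Lie algebra as $y\mapsto Ay+c$, with the origin chosen so that $Ac=0$. The semisimple part of its adjoint action is $\operatorname{ad}A$, which must vanish on the Lie algebra of $G_0$. So $G_0$ preserves the fixed set of the group $e^{tA}$, and $A=0$. Hence $G_0=\R^m$, and the stabilizer of $0$ is compact and discrete.
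\end{proof}

Trivialize the spinor bundle of $Y_j$ by the frame of Lemma \ref{coord}. An element of $\Gamma_j$ of bounded displacement then acts by a $\Spin(n)$-valued function which is constant up to $o(1)$ on bounded sets. Along a subsequence, the pairs formed by the isometry and this constant converge to a group $\widetilde G\subset G\times\Spin(n)$. Let $\mathsf H$ be its projection to $\Spin(n)$. By Lemma \ref{up}, $\mathsf H$ is a finite subgroup of $\Spin(m)$. The space $W=\mathbb S^{\mathsf H}$ is stable under Clifford multiplication by $\R^k$. Put
\[
D_0=\sum_{a\leq k}c(e_a)\partial_a\quad\text{on }L^2(\R^k;W).
\]

\begin{lemma}
We have $\dim W=r$.
\end{lemma}

\begin{proof}
For $\gamma$ of bounded displacement, let $[\gamma]\in\mathsf H$ be the element nearest to its constant. For large $j$, this is multiplicative as long as displacements stay bounded. Let $S_j$ be the generating set of $\Gamma_j$ given by loops of $h_j$-length at most $3\diam(F_j,h_j)$. Following a path in the graph $\widetilde F_j$, we write any $\gamma$ of bounded displacement as a word in $S_j$ whose partial products have bounded displacement. So $[S_j]$ generates $\mathsf H$.

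By Proposition \ref{smooth} and Theorem \ref{ruh}, $\nabla^{\rm aff}$-transport along the lifts of these loops stays within $o(1)$ of the identity in our frame. Hence the spin holonomy satisfies $\rho_j(s)=[s]+o(1)$, uniformly for $s\in S_j$. The groups $\rho_j(\Gamma_j)$ have bounded order, so their elements are words of bounded length, and they converge to $\mathsf H$. Their elements are uniformly separated, again because the orders are bounded. So the averaging projections on $\mathbb S$ converge, and their ranks eventually agree.
\end{proof}

Let $\ell$ be the number of elements of $\Gamma_j$ of displacement less than $2R$. Counting lifts gives, for Riemannian volumes and any function $h\geq0$,
\begin{equation}\label{lift}
\int_{B(o_j,R)}h\circ\pi_j\leq\ell\int_{B(x_j,R)}h\leq\int_{B(o_j,3R)}h\circ\pi_j .
\end{equation}
Applying this also to $h=1$, we see that averages on $N_j$ and on $Y_j$ control each other.

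We say that spinors $\psi_j$ on $N_j$ \emph{converge locally} to $u\in L^2_{\rm loc}(\R^k;W)$ if their lifts converge to $u$ in $L^2_{\rm loc}(\R^n;\mathbb S)$. They \emph{converge strongly} if also $\|\psi_j\|\to\|u\|<\infty$. For $u\in C_c(\R^k;W)$, define a measurable spinor $I_ju$ by giving it the components $u(f_j(y))$ at a lift of $y$ nearest to $o_j$. Since $\mathsf H$ fixes $W$, its lift converges to $u$ locally uniformly, and $I_ju\to u$ strongly. By \eqref{lift} and density, local convergence implies $L^1_{\rm loc}$ convergence of pointwise inner products on $N_j$.

The spinors $I_ju$ have no regularity. None is needed, because the resolvent will supply it.

\begin{proposition}\label{tangent}
Let $D_j$ be the Dirac operator of $N_j$.
\begin{enumerate}
\item A sequence $\psi_j$ which is bounded in $W^{1,2}$ on each ball subconverges locally to some $u$, and the lifts of $\nabla\psi_j$ converge weakly to $du$.
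\item If $\eta_j\to\eta$ strongly and $\varphi\in C_0(\R)$, then $\varphi(D_j)\eta_j\to\varphi(D_0)\eta$ strongly.
\item If functions $\chi_j$ with uniformly bounded supports converge uniformly to $\chi\in C_c(\R^k)$, then $\Tr(\chi_je^{-D_j^2})\to r(4\pi)^{-k/2}\int\chi$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Work on a ball of $Y_j$, where the lifts are bounded in $W^{1,2}$. Let $\psi^\tau=\psi\min(1,\tau/|\psi|)$. Then $|\nabla\psi_j^\tau|\leq|\nabla\psi_j|$, and $d\psi_j^\tau-\nabla\psi^\tau_j\to0$ in $L^1$ by Lemma \ref{coord}(1). So $(\psi_j^\tau)_j$ is precompact in $L^1$. By the Kato and Sobolev inequalities, $|\psi_j|$ is bounded in some $L^q$ with $q>2$. Hence $\psi_j$ subconverges in $L^2$ to some $u$. Since $\|\nabla\psi_j-\nabla\psi_j^\tau\|_{L^1}\leq C/\tau$, the weak limit of $\nabla\psi_j$ is $du$.

The limit is $\widetilde G$-invariant. Each translation of $\R^m$ is the square of a translation, so it occurs in $\widetilde G$ with spin part $1$. Thus $u$ is a function on $\R^k$, and it takes values in $W$.

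(2) By \eqref{heat} and (1), $\psi_j=(D_j\pm\mathrm i)^{-1}\eta_j$ subconverges locally to some $u\in L^2$ with $(D_0\pm\mathrm i)u=\eta$. This equation determines $u$. Moreover $\|\psi_j\|^2=|\operatorname{Im}\langle\psi_j,\eta_j\rangle|\to\|u\|^2$, since no mass of $\eta_j$ escapes. The Stone--Weierstrass theorem gives the general case.

(3) The trace is $\iint\chi_j(x)|K_j(x,y)|^2$, where $K_j$ is the kernel of $e^{-D_j^2/2}$. By \eqref{heat}, the tails of this integral are uniformly small, and $K_j$ is locally bounded in $L^\infty\cap W^{1,2}$. The argument of (1) on $Y_j\times Y_j$ gives subconvergence in $L^2_{\rm loc}$. By (2), the limit is the kernel of $e^{-D_0^2/2}$.
\end{proof}

\section{Collapsing All Other Fibers}\label{s:other}

\subsection{Divergence of the average scalar curvature}

Let $M$ be closed with $\sec\geq-1$, and let $z\in M$. For a unit speed geodesic $\gamma:[0,t]\to M$ starting at $z$, put $A=R(\cdot,\gamma')\gamma'+1\geq0$ on $\gamma'^\perp$. Let $P=-d^2/ds^2+1$ with Dirichlet conditions, and $K=P^{-1/2}AP^{-1/2}\geq0$. The index of $\gamma$ is the number of eigenvalues of $K$ above $1$. The Jacobian of $\exp_z$ in polar coordinates is
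\[
(\sinh t)^{n-1}\det(1-K).
\]
This is the Gel'fand--Yaglom formula \cite{GY}. To check it, replace $A$ by $\zeta A$: both sides agree at $\zeta=0$, and by variation of constants both have logarithmic derivative $-\tr((P-\zeta A)^{-1}A)$.

If $\gamma$ has index $0$, then $\det(1-K)\geq1-\tr K$. If it has index $1$, then $|\det(1-K)|\leq\tr K$, because all factors but one lie in $[0,1]$. Let $n_a(y,L)$ be the number of geodesics from $z$ to $y$ of index $a$ and length less than $L$. Let $V(L)$ be the volume of a hyperbolic ball of radius $L$, and put
\[
E(z,L)=\int_{S_zM}\int_0^L(\sinh t)^{n-1}\tr K\,dt\,dv .
\]
The area formula gives
\begin{equation}\label{count}
\int_Mn_0(y,L)\,dy\geq V(L)-E(z,L),\qquad\int_Mn_1(y,L)\,dy\leq E(z,L).
\end{equation}
We have $\tr K\leq t\int_0^t(\Ric(\gamma',\gamma')+n-1)\,ds$, and the geodesic flow preserves Liouville measure. So for $L\leq1$,
\begin{equation}\label{avg}
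\int_{B(x,a)}E(z,L)\,dz\leq C(n)L^{n+2}\int_{B(x,a+L)}(\Sc+n(n-1)).
\end{equation}

\begin{lemma}\label{short}
Suppose that $3E(z,7R)<V(R)$. Then there is a local isometry $\pi:(Y,o)\to(M,z)$ such that $Y=B(o,R)$, all smaller closed balls about $o$ are compact, and $\vol Y\geq V(R)-2E(z,7R)$.
\end{lemma}

\begin{proof}
Let $\Omega_y^L$ be the space of paths from $z$ to $y$ of length less than $L$. For almost every $y$, it has the homotopy type of a complex with $n_a(y,L)$ cells of dimension $a$ \cite[\S\S16--17]{Mi}. So the number $\beta(y)$ of components of $\Omega_y^{7R}$ which meet $\Omega_y^R$ satisfies
\begin{equation}\label{morse}
\beta(y)\geq n_0(y,R)-n_1(y,7R).
\end{equation}

Call a loop \emph{$L$-trivial} if it is joined to the constant loop in $\Omega^L_z$. We claim that every $6R$-trivial loop $\alpha$ of length less than $2R$ is $4R$-trivial. Suppose not. For every $\gamma\in\Omega_y^R$, the paths $\gamma$ and $\alpha\gamma$ are joined in $\Omega_y^{7R}$. They are not joined in $\Omega_y^{3R}$, as one sees by appending $\gamma^{-1}$. So each component counted by $\beta(y)$ has two $0$-cells, and hence a $1$-cell. Then \eqref{morse} gives $n_0(y,R)\leq2n_1(y,7R)$ almost everywhere. This contradicts \eqref{count}, and proves the claim.

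For $\gamma_0,\gamma_1\in\Omega_y^R$, write $\gamma_0\approx\gamma_1$ if $\gamma_0\gamma_1^{-1}$ is $4R$-trivial. If $\gamma_0\approx\gamma_1\approx\gamma_2$, then $\gamma_0\gamma_2^{-1}$ is $6R$-trivial. So $\approx$ is an equivalence relation, by the claim. Paths joined in $\Omega_y^R$ are equivalent. If $\gamma_0c$ and $\gamma_1c$ have length less than $R$, they are equivalent if and only if $\gamma_0$ and $\gamma_1$ are.

With these properties, the usual construction of the universal cover makes the set $Y$ of classes a Hausdorff manifold, on which the endpoint map $\pi$ is a local diffeomorphism. Pull back the metric. Every path from $z$ of length less than $R$ lifts and ends at its own class. The Hopf--Rinow argument gives the compactness of balls. Finally, equivalent paths are joined in $\Omega_y^{5R}$, so $\#\pi^{-1}(y)\geq\beta(y)$. Now integrate \eqref{morse}.
\end{proof}

\begin{proposition}\label{diverge}
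Let $M_i\to X$ with $\sec\geq-1$. If no $F_i$ is an infranilmanifold, then
\begin{equation}\label{big}
\inf_{x\in M_i}\int_{B(x,a)}\Sc\,d\mu_i\longrightarrow\infty\qquad\text{for every }a>0 .
\end{equation}
\end{proposition}

\begin{proof}
Suppose not. Regular points are dense and $\Sc+n(n-1)\geq0$. So, along a subsequence, the $\mu_i$-integral of $\Sc+n(n-1)$ is bounded on balls of fixed radius about points $p_i$ tending to a regular point. Let $a_j\to0$. By \eqref{avg} and volume comparison, the average of $E(\cdot,L)$ over $B(p_i,a_j)$ is at most $C_jL^{n+2}$ for $L\leq a_j$, uniformly in $i$.

Choose $R_j\leq a_j/7$ with $C_jR_j^2\to0$, put $s_j=R_j/j$, and choose $i_j$ with $\varepsilon_{i_j}/s_j\to0$. There are $z_j\in B(p_{i_j},a_j)$ with $E(z_j,7R_j)=o(V(R_j))$. Lemma \ref{short} gives balls $Y_j$ of asymptotically maximal volume. By volume comparison and volume rigidity \cite{CC}, $s_j^{-1}Y_j\to\R^n$. So the blow-up $(s_j^{-1}M_{i_j},z_j)$ has a Euclidean cover, contrary to Proposition \ref{smooth}.
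\end{proof}

\subsection{From averages to eigenvalues}

The Lichnerowicz formula does not convert \eqref{big} into an eigenvalue bound, because a spinor may be small where the curvature is large. We will change the metric, and we will control the change of connection only in $L^1$. The next lemma, an analogue of Buser's inequality, shows that this is enough.

\begin{lemma}\label{buser}
On a closed spin manifold with $\Sc\geq4\alpha^2$, $\alpha>0$, every spinor with $|\psi|\leq1$ satisfies $\alpha\int|\psi|^2\leq4\sqrt n\int|D\psi|$.
\end{lemma}

\begin{proof}
Let $\phi=D^{-1}\psi$, so that $\|\nabla\phi\|^2+\alpha^2\|\phi\|^2\leq\|\psi\|^2$. Let $\phi^\tau=\phi\min(1,\tau/|\phi|)$. Then $|\nabla(\phi-\phi^\tau)|\leq|\nabla\phi|$, and $\phi-\phi^\tau$ vanishes outside a set of volume at most $\|\psi\|^2/(\alpha\tau)^2$. Hence
\[
\|\psi\|^2=\langle\phi^\tau,D\psi\rangle+\langle D(\phi-\phi^\tau),\psi\rangle\leq\tau\int|D\psi|+\frac{\sqrt n}{\alpha\tau}\|\psi\|^2 .
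\]
Take $\tau=2\sqrt n/\alpha$.
\end{proof}

For a spacelike hypersurface with past-directed unit normal $\nu$, let $S=\bar\nabla\nu$, and let $\sigma_1,\sigma_2$ be the first two elementary symmetric functions of $S$. The hypersurface is \emph{admissible} if $\sigma_1,\sigma_2>0$.

\begin{theorem}[{\cite[Theorem 0.2]{Ge}; see also \cite{En}}]\label{gerhardt}
In a globally hyperbolic manifold with a compact Cauchy hypersurface, let $\Omega$ be a connected precompact open set bounded by two smooth, connected, achronal, spacelike hypersurfaces. Suppose that $\bar\Omega$ carries a strictly convex function. Let $f(x,\nu)\geq c>0$ be smooth, with $|\partial_xf|\leq C(1+|\nu|^2)$ and $|\partial_\nu f|\leq C(1+|\nu|)$ in an auxiliary Riemannian metric. Suppose that both boundaries are admissible, with $\sigma_2\geq f$ on the future one and $\sigma_2\leq f$ on the past one. Then $\bar\Omega$ contains a closed admissible spacelike graph with $\sigma_2=f(x,\nu)$.
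\end{theorem}

The solution is $C^{4,\alpha}$, hence smooth by elliptic regularity. We use only its existence, and no uniform estimate from \cite{Ge}.

\begin{proposition}\label{gap}
Let $M_i$ be closed spin $n$-manifolds of bounded diameter, with $\Ric\geq-(n-1)$, which satisfy \eqref{big}. Then $\min|\Sp(D_i)|\to\infty$.
\end{proposition}

\begin{proof}
Suppose not. By \eqref{heat} and \eqref{sup}, a subsequence has eigenspinors $\psi$ with $|\psi|\leq1$, $\int|\psi|^2d\mu_i\geq c_0>0$ and $\int|\nabla\psi|\,d\mu_i\leq C_0$. Multiply all distances by a fixed $\kappa\geq2$, to be chosen last. Then \eqref{big} persists, $\int|\nabla\psi|\,d\mu_i\leq C_0/\kappa$, and
\[
P:=\Ric+(n-1)g\geq\tfrac{n-1}2\,g .
\]
We drop the index $i$, and divide all volume elements by $\vol M$.

\emph{Step 1: a spacelike graph.} Give $(0,\infty)\times M$ the metric $\bar g=-dt^2+t^2g$, with $\partial_t$ past-directed. Its Ricci tensor vanishes on $\partial_t$ and equals $P$ on $TM$. So $\overline{\Ric}\geq0$ and $\overline{\Sc}=t^{-2}\tr P$. The function $1/t$ is strictly convex, its Hessian being $2t^{-3}dt^2+t^{-1}g$.

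Put $w=(t^2-1)/2$, and choose $\theta\in(0,\frac14]$ with $\theta\max\tr P\leq n(n-1)$. Consider the equation
\begin{equation}\label{pde}
2\sigma_2=(\theta+w)\,\overline{\Sc}+2\,\overline{\Ric}(\nu,\nu).
\end{equation}
A level set of $t$ has $2\sigma_2=n(n-1)/t^2$. So $\{w=0\}$ and $\{w=2\}$ are barriers, and Theorem \ref{gerhardt} gives a solution $\Sigma$ with $0\leq w\leq2$. Let $g'$ and $\mu'$ be its metric and measure. By the Gauss equation,
\begin{equation}\label{gauss}
\Sc'=\overline{\Sc}+2\overline{\Ric}(\nu,\nu)-2\sigma_2=(1-\theta-w)\,t^{-2}\tr P .
\end{equation}

\emph{Step 2: the height tends to zero.} The field $t\partial_t=-\bar\nabla w$ has covariant derivative the identity. Along $\Sigma$ write $t\partial_t=h\nu-Z$, where $Z=\nabla'w$. Then
\[
\nabla'Z=hS-1,\qquad h^2=t^2+|Z|^2,\qquad h\,d\mu'=t^{n+1}d\mu .
\]
Let $T=\sigma_1-S$. Admissibility gives $|S|<\sigma_1$, so $T>0$. The Codazzi equation gives $(\operatorname{div}T)(Z)=-\overline{\Ric}(Z,\nu)=-h\,\overline{\Ric}(\nu,\nu)$. Using \eqref{pde}, we obtain the Minkowski identities
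\begin{align*}
\operatorname{div}Z&=h\sigma_1-n,\\
\operatorname{div}(TZ)&=h\big((\theta+w)\overline{\Sc}+\overline{\Ric}(\nu,\nu)\big)-(n-1)\sigma_1 .
\end{align*}
Integrating them in turn gives
\[
\int\sigma_1\,d\mu'\leq C(n),\qquad\int w\tr P\,d\mu\leq C(n).
\]
Since $\Sigma$ is spacelike, $w$ is $5$-Lipschitz for $g$. So if $b=\max w$, then $w\geq b/2$ on a ball of radius $b/10$. By \eqref{big}, $b\to0$. As $\tr P\geq1$, \eqref{gauss} gives $\Sc'\geq\frac12$ for large $i$.

Now multiply the two identities by $w$ and integrate. This gives
\begin{equation}\label{small}
\int|Z|^2d\mu'+\int\langle TZ,Z\rangle\,d\mu'\leq C(n)\,b\longrightarrow0 .
\end{equation}
We have $d\mu'\leq t^nd\mu$ and $1\leq\int h\,d\mu'\leq\int(t+|Z|)\,d\mu'$. So $\mu'-\mu\to0$ in total variation.

\emph{Step 3: moving the spinor.} Along $\Sigma$, the map $e\mapsto e/t$ identifies $(TM,g,\nabla)$ with the bundle $\partial_t^\perp$ and its projected connection. Let $v=h/t$. The boost
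\[
Be=e+\frac{\langle e,\nu\rangle}{1+v}(\partial_t+\nu)
\]
is an isometry from $\partial_t^\perp$ onto $T\Sigma$. We use it to transport the spin structure and $\psi$. The two connections differ by the skew form $\omega(Y)(e,e')=\langle\nabla'_YBe-B\nabla_Ye,Be'\rangle$. It is determined by its values for $e$ in $\partial_t^\perp\cap T\Sigma=Z^\perp$. For such $e$, differentiating $B$ gives
\[
\omega(Y)(e,e')=-\frac{\langle e',\nu\rangle}{1+v}\,\langle e,SY+Y/t\rangle .
\]
Here $|\langle e',\nu\rangle|\leq|Z||e'|$. With $\zeta=Z/|Z|$ we also have
\[
\big|S|_{Z^\perp}\big|^2=|S|^2-|S\zeta|^2\leq\sigma_1^2-\langle S\zeta,\zeta\rangle^2\leq2\sigma_1\langle T\zeta,\zeta\rangle .
\]
Thus $|\omega|\leq C(\sigma_1\langle TZ,Z\rangle)^{1/2}+C|Z|$. By \eqref{small} and the Cauchy--Schwarz inequality, $\int|\omega|\,d\mu'\to0$.

Covectors satisfy $|\cdot|_{g'}\leq h|\cdot|_g$, and $h\,d\mu'=t^{n+1}d\mu$. Therefore
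\[
\int|D'\psi|\,d\mu'\leq\sqrt n\,C_0/\kappa+o(1),\qquad\int|\psi|^2d\mu'\geq c_0-o(1).
\]
Lemma \ref{buser} for $g'$ gives $c_0/\sqrt8\leq4nC_0/\kappa$. This is false for large $\kappa$.
\end{proof}

\section{The Collapse Result}\label{s:main}

We now prove our main theorem.

\begin{theorem}\label{main}
Let closed connected spin $n$-manifolds $M_i$ with $\sec\geq-1$ converge to a compact space $X$ of dimension $k$. Let $(C(M_i),\Hi_i,D_i)$ be their Dirac spectral triples, and assume that $r(F_i)=r$ for large $i$.
\begin{enumerate}
\item If $r=0$, then $\min|\Sp(D_i)|\to\infty$, and no subsequence of the triples converges for the spectral propinquity.
\item If $r>0$, every subsequence has a further subsequence which converges for the spectral propinquity to a triple $(C(X),L^2(X,\mu;\C^r),D)$, where $\mu=\lim\mu_i$. The eigenvalues converge with multiplicity. The limit induces the metric of $X$, and as $\lambda\to\infty$,
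\[
\#\{\text{eigenvalues of $D$ in }[-\lambda,\lambda]\}\sim r\,\frac{\omega_k\mathcal H^k(X)}{(2\pi)^k}\,\lambda^k .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
By Propositions \ref{diverge} and \ref{gap}, the spectrum escapes along any subsequence whose fibers are not infranil. So we assume that every $F_i$ is infranil, and allow $r=0$.

\emph{Step 1: a limit operator.} Let $\psi_{i,l}$ be an eigenbasis of $D_i$, orthonormal for $\mu_i$, with eigenvalues $\lambda_{i,l}$ ordered by absolute value. By \eqref{sup}, $|\lambda_{i,l}|\to\infty$ as $l\to\infty$, uniformly in $i$. Along a subsequence, for each $l$ either $\lambda_{i,l}\to\lambda_l\in\R$ or $|\lambda_{i,l}|\to\infty$. Let $\Hi$ have an orthonormal basis $e_l$ indexed by the $l$ of the first kind; possibly $\Hi=0$. Put $De_l=\lambda_le_l$ and $J_ie_l=\psi_{i,l}$. Truncating to finitely many $l$ proves conditions (1) and (3) of Lemma \ref{tunnel}, and also
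\begin{equation}\label{res}
\|\varphi(D_i)-J_i\varphi(D)J_i^*\|\to0\qquad(\varphi\in C_0(\R)).
\end{equation}

The functions $\langle\psi_{i,l},\psi_{i,l'}\rangle$ are bounded in $L^\infty\cap W^{1,2}$, so we may assume that they converge strongly to functions $G_{ll'}$. Let $f\in C(\mathcal Z)$ act on $\Hi$ by the matrix $\int fG_{ll'}\,d\mu$. If $f$ is Lipschitz, then $f\psi_{i,l}$ is bounded in graph norm, and so $\|f\psi_{i,l}-J_ife_l\|\to0$. By density, condition (2) of Lemma \ref{tunnel} holds. Hence the action is a unital representation of $C(X)$. Passing to the limit in matrix coefficients gives $\|[D,f]\|\leq\Lip(f)$ for real $f\in C(X)$.

Let $\Hi_x$ be the Hilbert space spanned by vectors $e_l(x)$ with Gram matrix $G(x)$. The isometry $e_l\mapsto e_l(\cdot)$ into $\int^\oplus\Hi_x\,d\mu$ compresses multiplication to a representation. Its range is therefore $C(X)$-invariant, and so it is onto. Moreover,
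\begin{equation}\label{inner}
\langle J_i\xi,J_i\xi'\rangle(\cdot)\to\langle\xi,\xi'\rangle(\cdot)\quad\text{in }L^1,\text{ uniformly for }\xi,\xi'\in\mathcal B(D).
\end{equation}

\emph{Step 2: the multiplicity is at most $r$.} Otherwise some $r+1$ of the vectors $e_l(x)$ are independent on a set of positive measure. Let $\nu$ be a weak limit of $\sum|\nabla\psi_{i,l}|^2\mu_i$, summed over these $l$. In that set, choose a regular Lebesgue point $p$ of their Gram matrix such that $\nu(B(p,s))=O(\mu(B(p,s)))$ as $s\to0$. Blow up at $p$, with $s_j\to0$ and $i_j$ growing fast enough. The $r+1$ spinors stay bounded, their rescaled derivatives tend to $0$ in $L^2_{\rm loc}$, and their Gram matrix tends to its value at $p$. By Proposition \ref{tangent}(1), they converge to $r+1$ independent constant vectors in $W$. This is impossible.

If $r=0$, it follows that $\Hi=0$, so the spectrum escapes. A limit for the spectral propinquity would have an eigenvalue, which would be a limit of eigenvalues. This proves (1). From now on $r>0$.

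\emph{Step 3: the multiplicity is $r$.} Let $q_j\in X$ tend to a regular point $p$, and let $s_j\to0$. Rescale $X$ at $q_j$ by $s_j^{-1}$, and normalize $\mu$ and the norm of $\Hi$ as for a blow-up. For fixed $j$ this changes norms by fixed factors. So we may choose $i_j$ so large that the errors in \eqref{res}, \eqref{inner} and Lemma \ref{tunnel}(1) tend to $0$ in the rescaled norms. Proposition \ref{tangent} for the resulting blow-up then gives:
\begin{itemize}
\item[(A)] If $\xi_j\in\Hi$ is bounded in the graph norm of $s_jD$, then $|\xi_j|^2$ subconverges in $L^1_{\rm loc}$.
\item[(B)] For $u\in C_c^\infty(\R^k;W)$, put $\xi_j(u)=(1+s_j^2D^2)^{-1}J_{i_j}^*I_j(1+D_0^2)u$. All pointwise inner products among vectors of the forms $\xi_j(u)$ and $s_jD\xi_j(u)$ converge in $L^1$ to those among the corresponding $u$ and $D_0u$.
\end{itemize}
Take $q_j=p$, and apply (B) to $r$ sections which are pointwise orthonormal on the unit ball. We see that $\{x:\dim\Hi_x<r\}$ has density $0$ at every regular point, so it is null. Thus $\Hi\cong L^2(X,\mu;\C^r)$.

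\emph{Step 4: the metric.} Let $f\in C(X)$ be real, with $\|[D,f]\|\leq1$. We show that $\Lip(f)\leq1$. Let $\mathfrak m(q,s)$ be a median of $f$ on $B(q,s)$. In the setting of Step 3, fix $\eta\in(0,1)$, radii $s_j',s_j''\in[\eta s_j,s_j]$, and points $q_j'$ within $s_j$ of $q_j$. For $A>0$, put
\[
f_j=A\arctan\frac{f-\mathfrak m(q_j,s_j')}{As_j}.
\]
The derivative of $A\arctan(\cdot/A)$ is the Fourier transform of a probability measure, and $\|[D,e^{\mathrm itf}]\|\leq|t|$. Hence $\|[s_jD,f_j]\|\leq1$.

Applying (A) to $(f_j+2A)\xi_j(u)$ shows that $f_j$ subconverges locally in measure to a function $g$ on $\R^k$. By (B), the commutator bound passes to the limit:
\[
\Big|\int g\,\big(\langle D_0u,u'\rangle-\langle u,D_0u'\rangle\big)\Big|\leq\|u\|\|u'\|.
\]
So Clifford multiplication by $dg$ has norm at most $1$ on $W\neq0$, and $g$ is $1$-Lipschitz. A limit of medians of $f_j$ on balls is a value of $g$ on the closed limit ball. Letting $A\to\infty$, we obtain
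\[
|\mathfrak m(q_j,s_j')-\mathfrak m(q_j',s_j'')|\leq d(q_j,q_j')+s_j'+s_j''+o(s_j).
\]

This holds for all such sequences. Hence $|\mathfrak m(q,s)-\mathfrak m(q,s/2)|\leq2s$ for all $q$ near $p$ and all small $s$. Summing gives $|\mathfrak m(q,s)-f(q)|\leq4s$. Now take $s_j=d(q_j,q_j')$ and $s_j'=s_j''=\eta s_j$, and let $\eta\to0$. We find
\[
\limsup_{q,q'\to p}\frac{|f(q)-f(q')|}{d(q,q')}\leq1
\]
at every regular point $p$. The regular set is convex and dense, so $\Lip(f)\leq1$. Thus the triple induces the metric of $X$, and Lemma \ref{tunnel} gives convergence for the spectral propinquity.

\emph{Step 5: Weyl's law.} Put $\chi_{p,s}(x)=(s-d(p,x))_+\big/\int(s-d(q,x))_+\,d\mathcal H^k(q)$. Then
\[
s^k\Tr e^{-s^2D^2}=\int_X\Tr\big(s^k\chi_{p,s}\,e^{-s^2D^2}\big)\,d\mathcal H^k(p).
\]
By \eqref{sup}, each trace is the limit of the corresponding traces on $M_i$. Since $\mathcal H^k(B(x,s))\geq cs^k$, the functions $s^k\chi_{p,s}$ are uniformly bounded, and they are supported in $\bar B(p,s)$. So the integrand is bounded, by \eqref{heat}. At a regular point these functions converge uniformly, after rescaling, to a function of integral $1$. By Proposition \ref{tangent}(3), the integrand tends there to $r(4\pi)^{-k/2}$. Dominated convergence and Karamata's theorem complete the proof.
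\end{proof}

\section{Examples}\label{sec:examples}\label{s:ex}

\subsection{Collapsing to a point}

In \cite[\S4.1]{FL}, a fixed triple is shrunk to a point, and its harmonic spinors remain. Theorem \ref{main} gives a uniform statement, in which both the manifold and the metric vary.

\begin{corollary}
There are $\varepsilon,c,C>0$, depending only on $n$, with the following property. Let $M$ be a closed spin $n$-manifold with $\diam M=1$ and $\sec\geq-\kappa^2$, where $0<\kappa\leq\varepsilon$. Then its Dirac operator has exactly $r(M)$ eigenvalues in $[-c,c]$, and they lie in $[-C\kappa,C\kappa]$.
\end{corollary}

\begin{proof}
It suffices to show $|\lambda_r|\leq C\kappa$ and $|\lambda_{r+1}|>c$, with $r=r(M)$, and then to decrease $\varepsilon$. If this fails, there are $M_i$ with a common $r$ and $\kappa_i\to0$, for which either $|\lambda_{i,r}|/\kappa_i\to\infty$ or $\lambda_{i,r+1}\to0$. Rescale to diameter $\kappa_i$ in the first case, and to $\max(\kappa_i,|\lambda_{i,r+1}|)$ in the second. Then $\sec\geq-1$, the limit is a point, and $F_i=M_i$. By Theorem \ref{main}, exactly $r$ eigenvalues stay bounded along a subsequence. This is a contradiction in both cases.
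\end{proof}

In particular, simply connected spin manifolds with $\sec\geq0$ satisfy the uniform bound $|\lambda_1|\diam M\geq c(n)$. For results on small Dirac eigenvalues under two-sided curvature bounds, see Ammann and Sprouse \cite{AS}.

\subsection{Collapsing the orbits of a compact group}

Let a nontrivial compact connected Lie group $G$ act effectively and isometrically on a closed spin manifold $M$. Give $G$ a bi-invariant metric, and let $g_\varepsilon$ be the quotient metric on $M=(M\times\varepsilon G)/G$. As $\varepsilon\to0$, these metrics converge to $M/G$ with curvature bounded below \cite{Ya}. The curvature is in general unbounded above near singular orbits.

\begin{corollary}
If $G$ is a torus and its action lifts to the spin structure, the Dirac spectral triples of $(M,g_\varepsilon)$ subconverge for the spectral propinquity to a triple of multiplicity $2^{\lfloor n/2\rfloor}$ which induces the metric of $M/G$. In every other case the spectrum escapes to infinity.
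\end{corollary}

\begin{proof}
Near a principal orbit, the projection to $M/G$ is a Riemannian submersion whose O'Neill tensors stay bounded. So normal coordinates on the quotient give charts, and the regular fiber is the principal orbit. Its universal cover is the product of a Euclidean space and a compact homogeneous space of the semisimple part of $G$. If the orbit is infranil, this compact factor is a point, and effectiveness forces $G$ to be a torus.

For a torus, the fiber is $G$ with its invariant framing, so $\rho$ takes values in $\{\pm1\}$. It is trivial exactly when the action lifts. Now apply Theorem \ref{main}.
\end{proof}

For free circle actions, this is the distinction between projectable and nonprojectable spin structures in \cite{AB} and \cite[\S6]{FL}. The corollary shows that the same distinction decides convergence in the presence of fixed points.

\end{document}
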